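\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Tm}{T_{\max}}
\newcommand{\cB}{\overline{B}}

\title[Willmore flow with arbitrary initial energy]{An existence theorem for the Willmore flow\\ with arbitrary initial energy}
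\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Take any smooth immersion of a closed connected surface in $\R^n$, with no restriction on energy, genus or codimension. We prove that its Willmore flow extends to a weak solution defined for all times. The solution is a continuous family of integral varifolds. At almost every time it is a $W^{4,2}$ surface outside finitely many points, and the gradient flow equation holds also across these points. We also construct continuations which are smooth outside finitely many times and finitely many fixed or moving points. After normalization of the area, the weak solution converges along a sequence of times to a Willmore surface with point singularities.

\medskip
\noindent\textsc{Keywords:} Willmore flow, weak solutions, varifolds, curvature concentration.

\noindent\textsc{AMS Math Subject Classification (2020):} 53E40 (primary), 49Q20, 35K41.
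\end{abstract}
\maketitle

\section{Introduction}

A family of immersions $f(t)\colon\Sigma\to\R^n$ of a closed surface is a \emph{Willmore flow} if it solves the fourth order parabolic system
\begin{equation}\label{e:WF}
\partial_tf=-\bW(f),
\end{equation}
where $\bW(f)$ is the $L^2$ gradient of the energy $\cW(f)=\frac12\int_\Sigma|H|^2\,d\mu$. The classical solution lives on a maximal interval $[0,\Tm)$. By a theorem of Kuwert and Sch\"atzle \cite{KS02}, $\Tm$ can be finite only if a definite amount of curvature concentrates in balls of vanishing radius. This paper addresses the problem of defining the flow for all times from an arbitrary initial surface.

For the harmonic map flow of surfaces, which concentrates in a similar way, the problem was solved by Struwe \cite{Struwe}: one passes to the weak limit at a singular time, forgets the bubbles, and starts again. For \eqref{e:WF} the last step is the obstacle. Once the bubbles are forgotten the surface may have branch points, and then the known short-time existence theorems do not apply to it. To our knowledge, no global existence theorem for \eqref{e:WF} with general initial data has been available, even in a weak sense. Our hypotheses are the following.

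\begin{assumption}\label{ass}
We fix an integer $n\ge3$, a closed connected surface $\Sigma$, orientable or not, and a smooth immersion $f_0\colon\Sigma\to\R^n$.
\end{assumption}

In informal terms, the main result is this.

\begin{theoremletter}\label{thm:A}
There is a weak Willmore flow $\{V_t\}_{t\ge0}$ which agrees on $[0,\Tm)$ with the classical flow of $f_0$. It is continuous in time and satisfies the energy inequality. For a.e.\ $t$, the varifold $V_t$ is an immersed $W^{4,2}$ surface outside finitely many points, and its normal velocity $v$ satisfies
\[
\delta\cW(V_t)(X)=-\int v\cdot X\,d\|V_t\|\qquad\text{for all }X\in C^2_c(\R^n;\R^n).
\]
\end{theoremletter}

The precise version is Theorem \ref{thm:main}. The vector field $X$ is not required to vanish at the singular points. This matters because points are not negligible for a fourth order problem on a surface: a solution of the equation on a punctured disc may be subject to a force at the puncture, which is the residue studied in \cite{KS04,BR}. Theorem \ref{thm:A} says that the total force at each singular point is zero. If such forces are allowed, we obtain a flow with the same kind of partial regularity as in Struwe's theorem.

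\begin{theoremletter}\label{thm:B}
For each $\kappa\in(0,\infty]$, the classical flow of $f_0$ has a global continuation which is a smooth Willmore flow outside finitely many times and the trajectories of finitely many points. If $\kappa=\infty$ these points are fixed. If $\kappa<\infty$ they move in the direction of steepest descent, with drag coefficient $\kappa$. The number of exceptional times and points is bounded in terms of $n$ and $\int_\Sigma|A_{f_0}|^2\,d\mu$.
\end{theoremletter}

We refer to Theorem \ref{thm:main2} for the details. Theorem \ref{thm:A} corresponds to $\kappa=0$. In Corollary \ref{cor} we show that the flow of Theorem \ref{thm:A}, rescaled to unit area, converges along a sequence of times to a compact Willmore surface with finitely many singular points. We do not prove uniqueness, we do not exclude that the surface shrinks away in finite time, and for $\kappa=0$ we obtain regularity only of almost every time slice. These questions are discussed in Section \ref{sec:limit}.

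\smallskip

Let us compare with earlier work. Global smooth solutions are known under smallness or symmetry assumptions: near round spheres \cite{Simonett}, for small tracefree curvature \cite{KS01}, for spheres in $\R^3$ with $\frac14\int|H|^2\le8\pi$ \cite{KS04}, and for tori of revolution under the same bound \cite{DMSS}. Above this threshold Blatt \cite{Blatt} found flows which become singular in finite or infinite time. The computations in \cite{MS} suggest that the time can be finite; we know of no proof, and Theorem \ref{thm:A} does not decide this. Blow-ups are analyzed in \cite{KS01,CFS}, and the Dirichlet problem in \cite{BS}. Palmurella and Rivi\`ere \cite{PR1,PR2} developed a parametric weak formulation, with global existence for spheres of small energy and a lower bound on the existence time in general. Varifolds have been used for related evolutions: \cite{BKS} constructs minimizing movements of the Canham--Helfrich energy in a Wasserstein metric, which is a different evolution from \eqref{e:WF}, and \cite{AJ} studies the varifold limit of the M\"obius-invariant Willmore flow at a finite final time.

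The idea behind our construction comes from the work of Stuvard and Tonegawa \cite{ST} on Brakke flow with fixed boundary. They multiply the velocity by a positive factor which is extremely small near the boundary and equal to one outside a shrinking neighborhood of it. The boundary then stays in place, while the damping leaves no trace in the limit equation. We apply this device to a set which the flow itself selects, namely the set where curvature concentrates. Bubbles are frozen instead of being removed, so that the approximate flows always consist of smooth immersions of $\Sigma$. Among the other ingredients, the curvature estimates follow the method of \cite{KS01,KS02}, singular times are counted by quanta of energy as in \cite{Struwe}, the notion of velocity is that of Mugnai and R\"oger \cite{MR}, and the use of time-dependent subsequences goes back to \cite{Brakke,Ilmanen}.

\section{Definitions, Notation, and Main Results}

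\subsection{Basic notation}
We write $B_r(x)$ and $\cB_r(x)$ for open and closed balls of $\R^n$. If $P$ is a finite set, $B_r(P)$ and $\cB_r(P)$ are the unions of the balls centered at its points. Euclidean derivatives are denoted by $D$. Unless stated otherwise, $C$ depends only on $n$.

An immersion $f\colon\Sigma\to\R^n$ has metric $g$, area measure $\mu$, second fundamental form $A$ with tracefree part $A^\circ$, and mean curvature vector $H=g^{ij}A_{ij}$. The connection and the Laplacian on normal-valued tensors are $\nabla$ and $\Delta$. The symbol $\|\cdot\|_{2,E}$ stands for the norm of $L^2(f^{-1}(E),\mu)$, and
\[
\omega_f(E):=\|A\|_{2,E}^2
\]
is the \emph{curvature measure} of $f$ on $\R^n$. With
\[
\cW(f)=\frac12\int_\Sigma|H|^2\,d\mu,\qquad \bW(f)=\Delta H+g^{ik}g^{jl}(A^\circ_{kl}\cdot H)A^\circ_{ij},
\]
a smooth family with normal velocity $v=\partial_tf$ satisfies
\begin{equation}\label{e:var}
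\frac{d}{dt}\cW(f)=\int_\Sigma\bW\cdot v\,d\mu,\qquad
\frac{d}{dt}\int_\Sigma\phi\,d\mu=\int_\Sigma\big(\partial_t\phi+v\cdot D\phi-\phi\,H\cdot v\big)\,d\mu
\end{equation}
for $\phi=\phi(x,t)$ of class $C^1$. Here and below, functions on $\R^n$ are composed with $f$ without change of notation.

Set $M:=\int_\Sigma(|A|^2+|H|^2)\,d\mu$, computed for $f_0$. We call a smooth immersion $f$ of $\Sigma$ \emph{admissible} if $\cW(f)\le\cW(f_0)$. By the Gauss--Bonnet theorem it satisfies $\int(|A|^2+|H|^2)\,d\mu\le M$. Simon's area and diameter estimates (\cite[Section 1]{Simon}; see also \cite[Appendix A]{KS04} and \cite{Topping}) give, for all $x$ and $\rho$,
\begin{equation}\label{e:simon}
\mu\big(f^{-1}(B_\rho(x))\big)\le CM\rho^2,\qquad (\operatorname{diam}f(\Sigma))^2\le CM\mu(\Sigma).
\end{equation}

\subsection{Varifolds and punctured surfaces}
We refer to \cite{Allard} for varifolds. The weight of $V$ is $\|V\|$, and $V_f$ is the integral $2$-varifold induced by an immersion $f$. If $V$ has generalized mean curvature $H\in L^2(\|V\|)$, we set $\cW(V)=\frac12\int|H|^2\,d\|V\|$.

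By a \emph{sheet} we mean the graph of a $W^{4,2}$ map over a disc in some $2$-plane. Sheets are of class $C^2$, and $\bW$ is an $L^2$ vector field on each of them. At $\mathcal H^2$-a.e.\ point of their intersection, two sheets have the same tangent plane and the same $A$ and $\bW$. Indeed, the derivatives of two Sobolev maps agree a.e.\ on the set where the maps agree.

\begin{definition}\label{def:punct}
A compactly supported integral $2$-varifold $V$ in $\R^n$ with mean curvature in $L^2(\|V\|)$ is a \emph{punctured surface} if there is a finite set $S$ of \emph{punctures} such that
\begin{itemize}
\item[(a)] near each point of $\R^n\setminus S$, $V$ is a finite sum of sheets;
\item[(b)] the second fundamental form $A$ of the sheets belongs to $L^2(\|V\|)$.
\end{itemize}
The field $\bW$ of the sheets is denoted by $\bW(V)$. It is determined $\|V\|$-a.e.\ by $V$.
\end{definition}

\subsection{First variation of the Willmore energy}
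Let $V$ be a punctured surface and $X\in C^2_c(\R^n;\R^n)$. Differentiating the energy of the image of $V$ under ${\rm id}+sX$ at $s=0$, sheet by sheet, leads to
\begin{equation}\label{e:dW}
\begin{split}
\delta\cW(V)(X):=\int\Big\{&H\cdot D^2X(e_i,e_i)+H\cdot DX(H)\\
&-2\big(H\cdot A(e_i,e_k)\big)\,e_i\cdot DX(e_k)+\tfrac12|H|^2\,e_i\cdot DX(e_i)\Big\}\,d\|V\|,
\end{split}
\end{equation}
where $e_1,e_2$ is an orthonormal basis of the tangent plane and repeated indices are summed. In particular
\begin{equation}\label{e:dWbound}
|\delta\cW(V)(X)|\le C\int\big(|A||D^2X|+|A|^2|DX|\big)\,d\|V\|.
\end{equation}
For a smooth immersion of $\Sigma$ we have $\delta\cW(V_f)(X)=\int_\Sigma\bW(f)\cdot X\,d\mu$.

\subsection{Weak Willmore flow}

\begin{definition}\label{def:weak}
A family $\{V_t\}_{t\ge0}$ of compactly supported integral $2$-varifolds in $\R^n$, each with mean curvature in $L^2$, is a \emph{weak Willmore flow} if the following conditions are met.
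\begin{itemize}
\item[(a)] For a.e.\ $t$, $V_t$ is a punctured surface, and $v(\cdot,t):=-\bW(V_t)$ defines an element of $L^2(d\|V_t\|\,dt)$.
\item[(b)] For every $T>0$,
\[
\cW(V_T)+\int_0^T\!\!\int|v|^2\,d\|V_t\|\,dt\le\cW(V_0).
\]
\item[(c)] There is $c\in L^2(0,\infty)$ such that, for all $\phi\in C^1_c(\R^n\times[0,\infty))$ and $0\le t_1<t_2$,
\[
\left|\,\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int(\partial_t\phi+v\cdot D\phi)\,d\|V_t\|\,dt\,\right|\le\int_{t_1}^{t_2}c(t)\sup|\phi(\cdot,t)|\,dt.
\]
\item[(d)] For a.e.\ $t$ and all $X\in C^2_c(\R^n;\R^n)$, $\ \delta\cW(V_t)(X)=-\int v\cdot X\,d\|V_t\|$.
\end{itemize}
\end{definition}

Condition (c) is a stronger form of the definition of normal velocity in \cite{MR}. For a smooth family it holds with the true normal velocity, by \eqref{e:var}. It holds with no other normal field, as one sees by taking $\phi$ of small amplitude with a prescribed normal derivative. It also makes $t\mapsto\|V_t\|$ continuous, so no part of the surface can disappear suddenly. Conditions (a) and (c) thus express \eqref{e:WF} away from the punctures, and (d) extends the equation across them.

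\subsection{Main results}
Let $f(t)$, $0\le t<\Tm$, be the maximal classical solution of \eqref{e:WF} with $f(0)=f_0$.

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, there is a weak Willmore flow $\{V_t\}_{t\ge0}$ with the following properties.
\begin{enumerate}
\item $V_t=V_{f(t)}$ for $0\le t<\Tm$.
\item The area $\cA(t)=\|V_t\|(\R^n)$ is $\frac12$-H\"older continuous. For some $T_*\in[\Tm,\infty]$ it is positive on $[0,T_*)$ and zero for $t\ge T_*$.
\item For every $t<T_*$, $V_t$ is a varifold limit of admissible immersions of $\Sigma$. For a.e.\ $t$ it has at most $CM$ punctures.
\item If $\Sigma$ is oriented, there are integral $2$-cycles $Z_t$ with $Z_0=(f_0)_\#[\Sigma]$ and $\|Z_t\|\le\|V_t\|$ such that, for all smooth compactly supported $2$-forms $\alpha$ and all $t_1<t_2$,
\[
Z_{t_2}(\alpha)-Z_{t_1}(\alpha)=\int_{t_1}^{t_2}Z_t(\iota_vd\alpha)\,dt.
\]
\end{enumerate}
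\end{theorem}

\begin{theorem}\label{thm:main2}
Under Assumption \ref{ass}, for every $\kappa\in(0,\infty]$ there is a family $\{V_t\}_{t\ge0}$ which satisfies (a)--(c) of Definition \ref{def:weak} and (1)--(4) of Theorem \ref{thm:main}. Moreover, there is a set $\mathcal T$ of at most $CM$ times and, on each component $I$ of $(0,\infty)\setminus\mathcal T$, there are at most $CM$ curves $p_l\in W^{1,2}_{loc}(I;\R^n)$ with disjoint graphs, such that the following holds.
\begin{enumerate}
\item If $t\in I$ and $x\ne p_l(t)$ for all $l$, then near $(x,t)$ the family is a finite sum of smooth embedded Willmore flows.
\item For all $\phi\in C^1_c(\R^n\times[0,\infty))$ and $0\le t_1<t_2$,
\[
\|V_t\|(\phi(\cdot,t))\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(\partial_t\phi+v\cdot D\phi-\phi\,H\cdot v\big)\,d\|V_t\|\,dt.
\]
\item If $\kappa=\infty$, the curves $p_l$ are constant. If $\kappa<\infty$, then for a.e.\ $t$ and all $X\in C^2_c(\R^n;\R^n)$,
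\[
\delta\cW(V_t)(X)=-\int v\cdot X\,d\|V_t\|-\kappa\sum_l\dot p_l(t)\cdot X(p_l(t)).
\]
\end{enumerate}
\end{theorem}

The behavior of the flow as $t\uparrow T_*$ is described by the next statement, which covers both $T_*=\infty$ and $T_*<\infty$.

\begin{corollary}\label{cor}
For the flow of Theorem \ref{thm:main} there are $t_k\uparrow T_*$ and $x_k\in\R^n$ such that the images of $V_{t_k}$ under $x\mapsto\cA(t_k)^{-1/2}(x-x_k)$ converge to a punctured surface $V_\infty$ of area one. Its sheets are smooth Willmore surfaces, $\cW(V_\infty)\le\cW(f_0)$, and $\delta\cW(V_\infty)(X)=0$ for all $X\in C^2_c(\R^n;\R^n)$.
\end{corollary}

\subsection{General strategy and structure of the paper}
We follow the flow until a fixed quantum of curvature sits in a very small ball, and we mark the center of that ball. From then on the Willmore velocity is multiplied by a tiny constant in the ball. The equation remains parabolic and still decreases $\cW$. The surface in the ball hardly changes as a measure, so by lower semicontinuity it keeps its curvature. Any later singularity therefore needs a new quantum, which we freeze in turn. Since the total curvature is at most $M$, after a bounded number of steps we have a flow of smooth immersions on an arbitrarily long time interval.

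A ball frozen in space would pull on the rest of the surface. We therefore let each ball translate, with velocity proportional to the force acting on it and with drag $\kappa$. This is again dissipative, and the energy identity bounds the forces by a multiple of $\sqrt\kappa$ in $L^2(dt)$. A ball of radius $r$ contains area $O(r^2)$, so the translation is invisible in the $L^2$ norm of the velocity when $r^2\ll\kappa$. Letting $r\to0$ gives Theorem \ref{thm:main2}. Letting also $\kappa\to0$ gives Theorem \ref{thm:main}.

Section \ref{sec:prelim} contains the analysis of the damped flow and a compactness result at fixed time. The approximate flows and their limit are constructed in Section \ref{sec:exist}. Conditions (a)--(c) are verified in Section \ref{sec:motion}. Section \ref{sec:marked} deals with the marked points and completes the proofs of the two theorems. Section \ref{sec:limit} proves Corollary \ref{cor}.

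\section{Preliminaries}\label{sec:prelim}

\subsection{Results from the literature}
The first statement combines Allard's compactness theorem \cite[Theorem 6.4]{Allard} with Hutchinson's semicontinuity theorem \cite[Theorem 5.3.2]{Hutch}. No subsequence is needed, because an integral varifold is determined by its weight.

\begin{theorem}\label{t:AH}
Let $h_j$ be admissible immersions such that $\|V_{h_j}\|$ converges, as Radon measures, in an open set $O\subset\R^n$. Then $V_{h_j}$ converges in $O$ to an integral varifold $V$ with mean curvature in $L^2$, and $\int_O|H|^2d\|V\|\le\liminf_j\|H_{h_j}\|^2_{2,O}$. If $\|V\|=\|V_h\|$ in $O$ for a smooth immersion $h$ of $\Sigma$, then $\omega_h(O)\le\liminf_j\omega_{h_j}(O)$.
\end{theorem}

Next we recall the interior estimates \cite[Theorem 3.5]{KS01}. Their proof consists of integral estimates with cut-off functions supported in the ball, so the equation is needed only there.

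\begin{theorem}\label{t:KS}
There are $\eps_1,c_1>0$, depending only on $n$, with the following property. Let $f(t)$, $0\le t\le T\le c_1\rho^4$, be a smooth family of immersions of $\Sigma$ which solves \eqref{e:WF} at all points mapped into $B_\rho(x)$, and let $\omega_{f(t)}(B_\rho(x))\le\eps_1$ for all $t$. Then $|\nabla^kA|\le C(n,k)\,t^{-(k+1)/4}$ at all points mapped into $B_{\rho/2}(x)$.
\end{theorem}

Finally, we use Hamilton's interpolation inequalities \cite[Corollaries 12.6 and 12.7]{Ham}. On a closed surface, for $0\le i\le m$,
\begin{equation}\label{e:ham}
\|\nabla^iA\|_{2m/i}\le C\|A\|_\infty^{1-i/m}\|\nabla^mA\|_2^{i/m},\qquad
\|\nabla^iA\|_{2}\le C\|A\|_2^{1-i/m}\|\nabla^mA\|_2^{i/m},
\end{equation}
with $C=C(n,m)$ independent of the metric and of the connection.

\subsection{Curvature estimates at a fixed time}
The following lemma is a variant of estimates in \cite[Section 2]{KS01}.

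\begin{lemma}\label{l:static}
There is $\eps_0\in(0,\eps_1]$, depending only on $n$, such that every smooth immersion $f$ of $\Sigma$ has the following properties. All balls are centered at a point $x$.
\begin{enumerate}
\item Suppose $|A|\le1/\rho$ on $f^{-1}(B_\rho)$. Then
\begin{equation}\label{e:W22}
\rho\|\nabla A\|_{2,B_{\rho/2}}+\rho^2\|\nabla^2A\|_{2,B_{\rho/2}}\le C\big(\rho^2\|\bW\|_{2,B_\rho}+\|A\|_{2,B_\rho}\big).
\end{equation}
If in addition $f(q)=x$, every normal-valued tensor $\Phi$ satisfies
\begin{equation}\label{e:sob}
\rho|\Phi|(q)\le C\sum_{i=0}^2\rho^i\|\nabla^i\Phi\|_{2,B_{\rho/2}}.
\end{equation}
\item If $\omega_f(B_\rho)\le\eps_0$, then
\[
\sup_{f^{-1}(B_{\rho/2})}|A|^2\le C\big(\rho^{-2}+\min\{\|\bW\|_{2,B_\rho},\|\nabla^2A\|_{2,B_\rho}\}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By scaling let $\rho=1$. The curvatures $R$ of the tangent and normal bundles are quadratic in $A$, hence bounded on $f^{-1}(B_1)$. We have $\Delta\nabla\Phi-\nabla\Delta\Phi=R*\nabla\Phi+\nabla(R*\Phi)$, where $*$ denotes a contraction. Let $\psi$ be a cut-off function between $B_s$ and $B_{s'}$, with $s<s'\le1$. Integrate by parts in $\int\psi^2|\nabla\Phi|^2$ and in $\int\psi^4|\nabla^2\Phi|^2$, moving the derivative off $R*\Phi$. Young's inequality gives
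\[
\|\nabla\Phi\|_{2,B_s}+\|\nabla^2\Phi\|_{2,B_s}\le C(n,s,s')\big(\|\Delta\Phi\|_{2,B_{s'}}+\|\Phi\|_{2,B_{s'}}\big)
\]
for $\Phi=H$ and $\Phi=A$. Since $|\Delta H|\le|\bW|+C|A|$, this controls $\nabla^2H$. Simons' identity $\Delta A=\nabla^2H+A*A*A$ then yields \eqref{e:W22}.

A neighborhood of $q$ is a graph, with gradient at most one, over a disc whose radius depends only on $n$. On this disc we apply the embedding $W^{1,2}\subset L^4$ to $|\Phi|$ and $|\nabla\Phi|$, and then $W^{1,4}\subset L^\infty$ to $|\Phi|$, using Kato's inequality. This proves \eqref{e:sob}.

(2) Let $q$ maximize $(\rho-|f-x|)|A|$ on $f^{-1}(\cB_\rho)$, and set $d=\rho-|f(q)-x|$ and $Q=|A|(q)$. On $f^{-1}(B_{\rho/2})$ we have $|A|\le2Qd/\rho$, which suffices if $Qd\le1$. Otherwise $s:=1/(2Q)<d/2$, and $|A|\le1/s$ on the preimage of $B_s(f(q))$. There we also have $|\bW|\le C(|\nabla^2A|+s^{-2}|A|)$. By (1),
\[
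\tfrac12=sQ\le C\big(s^2\min\{\|\bW\|_{2,B_\rho},\|\nabla^2A\|_{2,B_\rho}\}+\sqrt{\eps_0}\big).
\]
Choose $\eps_0$ with $C\sqrt{\eps_0}\le\frac14$. Then $Q^2$ is bounded by a multiple of the minimum, and $|A|\le2Q$ on $f^{-1}(B_{\rho/2})$.
\end{proof}

\subsection{Willmore flow with damping at marked points}
Fix $\zeta\in C^\infty_c(B_2(0);[0,1])$ with $\zeta=1$ on $B_1(0)$. Given $r>0$, $\delta\in(0,1)$ and \emph{marked points} $P=(p_1,\dots,p_L)$, $L\ge0$, define
\begin{equation}\label{e:cut}
\eta(x):=\prod_{l=1}^L\Big(1-(1-\delta)\,\zeta\Big(\frac{x-p_l}{r}\Big)\Big),\qquad b_l(x):=\zeta\Big(\frac{x-p_l}{2r}\Big),\qquad F_l:=\int_\Sigma b_l\bW\,d\mu.
\end{equation}
Then $\delta^L\le\eta\le1$, and $\eta=1$ outside $B_{2r}(P)$. We say that the marked points are \emph{separated} if their mutual distances are at least $8r$. In that case the $b_l$ have disjoint supports and $\eta=\delta$ on $B_r(P)$.

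\begin{definition}
A \emph{damped flow} with parameters $r,\delta$ and drag $\kappa\in(0,\infty]$ is a smooth family of immersions $f(t)$ of $\Sigma$ and of marked points $P(t)$ such that $f$ is admissible at the initial time and
\begin{equation}\label{e:damped}
\partial_tf=v:=-\eta\bW(f)+\sum_{l=1}^Lb_l\,\dot p_l^{\,\perp},\qquad \dot p_l=-\frac1\kappa F_l.
\end{equation}
Here $\perp$ is the normal projection. The \emph{dissipation} is
\[
\cD(t):=\int_\Sigma\eta|\bW|^2\,d\mu+\frac1\kappa\sum_{l=1}^L|F_l|^2.
\]
\end{definition}

Outside $B_{4r}(P(t))$ a damped flow solves \eqref{e:WF}.

\begin{lemma}\label{l:exist}
For all parameters, all admissible initial immersions and all initial marked points there is a damped flow on an interval $[0,T)$, $T>0$, which has no proper extension. Every damped flow satisfies
\begin{equation}\label{e:basic}
\frac{d}{dt}\cW(f)=-\cD,\qquad \|v\|_2\le\big(1+Cr\sqrt{ML/\kappa}\,\big)\sqrt{\cD},\qquad |F_l|\le\frac{CM}{r}.
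\end{equation}
\end{lemma}

\begin{proof}
The identity follows from \eqref{e:var}, because $\bW$ is normal. Hence $f(t)$ stays admissible. By \eqref{e:simon}, $\|b_l\|_2\le Cr\sqrt M$, which gives the bound on $v$. For $e\in\R^n$ we have $F_l\cdot e=\delta\cW(V_f)(b_le)$, so \eqref{e:dWbound} and \eqref{e:simon} give the bound on $F_l$.

Local existence reduces to the usual theory because, by \eqref{e:dW}, $F_l$ involves only two derivatives of $f$. Fix $\beta\in(0,\frac14)$. Let $\mathcal K$ be the set of curves $P\in C^{1,\beta}([0,\tau])$ whose initial position is the given one, whose initial velocity is the one required by \eqref{e:damped}, and which satisfy $[\dot P]_\beta\le1$. This set is convex and compact in $C^1$. For $P\in\mathcal K$, write the first equation of \eqref{e:damped} for a normal graph $u$ over the initial immersion. It becomes a quasilinear parabolic system with principal part $\eta\,g^{ij}g^{kl}\nabla^4_{ijkl}u$. If $\tau$ is small, this system has a unique solution, bounded in $C^{4+4\beta,1+\beta}$ independently of $P$.

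The resulting $F_l$ are then bounded in $C^{0,1/2}([0,\tau])$. So, for small $\tau$, the map
\[
P\mapsto P(0)-\frac1\kappa\int_0^{\,\cdot}(F_1,\dots,F_L)\,dt
\]
sends $\mathcal K$ to itself. It is continuous by uniqueness and the uniform bounds, and Schauder's theorem gives a fixed point. Parabolic regularity, applied alternately with the equation for $P$, shows that the solution is smooth. A reparametrization makes its velocity normal. Zorn's lemma provides a solution with no proper extension.
\end{proof}

Like the Willmore flow, a damped flow can stop only by concentration of curvature. The threshold does not depend on the parameters.

\begin{proposition}\label{p:cont}
Let $(f,P)$ be a damped flow on $[0,T)$, $T<\infty$. Suppose that for some $\rho>0$ we have $\omega_{f(t)}(B_\rho(x))\le\eps_0$ for all $x\in\R^n$ and $t<T$. Then the flow extends beyond $T$.
\end{proposition}

\begin{proof}
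In this proof $C$ may depend on the parameters, on $\rho$, $T$, the initial data and the order of differentiation, but not on $t$. By \eqref{e:basic}, the area and the $\dot p_l$ are bounded, and $\int_0^T\|\bW\|_2^2\,dt\le\delta^{-L}M$. Put $K=1+\|A\|_\infty$ and fix $k\ge2$. Lemma \ref{l:static}(2) and \eqref{e:ham} give
\begin{equation}\label{e:K}
K^4\le C(1+\|\bW\|_2^2),\qquad K^{2k}\le C(1+\|\nabla^2A\|_2^k)\le C(1+\|\nabla^kA\|_2^2).
\end{equation}

\smallskip
{\bf Step 1: evolution of $\nabla^kA$.} Let $\cP(w,d)$ denote finite sums of terms
\[
c*\nabla^{i_1}A*\dots*\nabla^{i_s}A,\qquad s\ge0,\quad \sum_\nu(i_\nu+1)\le w,\quad\sum_\nu i_\nu\le d.
\]
The coefficient $c$ is a tensor-valued function of position, tangent plane and time, bounded together with all its derivatives in the first two variables. Then $\nabla c\in\cP(1,0)$ and $\nabla\cP(w,d)\subset\cP(w+1,d+1)$. By \eqref{e:damped}, $v+\eta\Delta H\in\cP(3,0)$. The formulas for a normal variation (see \cite[Section 2]{KS02}) give $\partial_tg=-2A\cdot v$ and
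\[
\partial_t^\perp\nabla^kA=\nabla^{k+2}v+\sum_{i_1+i_2+i_3=k}\nabla^{i_1}A*\nabla^{i_2}A*\nabla^{i_3}v.
\]
By Simons' identity and commutation of derivatives, $\nabla^{k+2}\Delta H$ differs from $(\nabla^2)^*\nabla^2\nabla^kA$ by an element of $\cP(k+5,k+2)$. Here $(\nabla^2)^*$ is the formal adjoint of $\nabla^2$. Since $\nabla^i\eta\in\cP(i,i-1)$ for $i\ge1$, we obtain
\[
\partial_t^\perp\nabla^kA+\eta\,(\nabla^2)^*\nabla^{k+2}A\in\cP(k+5,k+3).
\]
Multiply by $\nabla^kA$ and integrate. We integrate by parts twice in the leading term, and once in each term which contains $\nabla^{k+3}A$. With $m=k+2$, the result is
\begin{equation}\label{e:dk}
\frac{d}{dt}\|\nabla^kA\|_2^2+2\delta^L\|\nabla^mA\|_2^2\le C\int_\Sigma|\nabla^kA|\,d\mu+C\sum J.
\end{equation}
The sum is finite, and each $J$ has the form $\int_\Sigma\prod_{\nu=1}^s|\nabla^{i_\nu}A|\,d\mu$ with
\[
s\ge2,\qquad i_\nu\le m,\qquad d:=\sum_\nu i_\nu\le2m-1,\qquad d+s\le2m+2.
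\]
The terms produced by $\partial_tg$ are of this form too.

\smallskip
{\bf Step 2: interpolation.} Let $\Lambda=(1+\|\nabla^mA\|_2)^{1/m}$. Interpolating between the two inequalities in \eqref{e:ham} gives
\[
\|\nabla^iA\|_q\le CK^{1-2/q}\Lambda^i\qquad\text{for }2\le q\le2m/i.
\]
Since $d/(2m)\le1\le s/2$, we can choose $q_\nu\in[2,2m/i_\nu]$ with $\sum_\nu1/q_\nu=1$. By the inequalities of H\"older and Young, for every $\theta>0$,
\[
J\le CK^{s-2}\Lambda^d\le CK^{2m-d}\Lambda^d\le\theta\Lambda^{2m}+C(\theta)K^{2m}.
\]
For small $\theta$, the part involving $\|\nabla^mA\|_2^2$ is absorbed in \eqref{e:dk}. As $K^{2m}=K^4K^{2k}$, it follows from \eqref{e:K} that $y=1+\|\nabla^kA\|_2^2$ satisfies
\[
y'\le C(1+\|\bW\|_2^2)\,y.
\]

\smallskip
{\bf Conclusion.} By Gronwall's lemma and \eqref{e:ham}, all norms $\|\nabla^kA\|_2$ are bounded on $[0,T)$. By \eqref{e:K} and \eqref{e:sob}, all covariant derivatives of $A$, and hence of $v$, are bounded pointwise. The metrics are then uniformly equivalent, and in fixed charts the Christoffel symbols and $f$ are bounded with all their derivatives, as at the end of the proof of \cite[Theorem 1.2]{KS02}. So $f(t)$ converges smoothly to an immersion as $t\uparrow T$. The marked points converge as well, and Lemma \ref{l:exist} continues the flow.
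\end{proof}

\subsection{The damping preserves curvature}
The next proposition says that the damped balls keep their curvature, and keep it spread out at a definite scale.

\begin{proposition}\label{p:freeze}
Fix an admissible immersion $h$, marked points $P_0$, a drag $\kappa$, and numbers $r,T,\gamma>0$. There are $\delta\in(0,1)$ and $s\in(0,r)$ with the following property. If a damped flow with parameters $r,\delta$ starts from $(h,P_0)$, and its marked points are separated on $[0,t]$ for some $t\le T$, then
\[
\omega_{f(t)}\big(B_r(P(t))\setminus\cB_s(x)\big)\ge\omega_h(B_r(P_0))-\gamma\qquad\text{for every }x\in\R^n.
\]
\end{proposition}

\begin{proof}
We may assume $L\ge1$. Choose $s\in(0,r)$ such that $\omega_h(\cB_{2s}(y))\le\gamma/(2L)$ for all $y$. Fix $l$ and $\phi\in C^1_c(B_r(0))$, and put $\phi_l=\phi(\cdot-p_l(t))$. On the support of $\phi_l$ we have $v=-\delta\bW+\dot p_l^\perp$. The divergence theorem for the field $\phi_l\,\dot p_l$ gives
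\[
\int_\Sigma\big(D\phi_l\cdot(\dot p_l^\perp-\dot p_l)-\phi_l\,H\cdot\dot p_l\big)\,d\mu=0.
\]
Hence \eqref{e:var} reduces to
\[
\frac{d}{dt}\int_\Sigma\phi_l\,d\mu=-\delta\int_\Sigma(D\phi_l-\phi_lH)\cdot\bW\,d\mu.
\]
By \eqref{e:basic}, the time integral of $\delta\|\bW\|^2_{2,B_r(P)}$ is at most $M$. Together with \eqref{e:simon}, this shows that $\int_\Sigma\phi_l\,d\mu$ changes on $[0,t]$ by at most
\begin{equation}\label{e:frozen}
CM(1+r)\sqrt{\delta T}\,\|\phi\|_{C^1}.
\end{equation}

Suppose that the claim fails for flows $(f^k,P^k)$ with $\delta_k\to0$, at times $t_k\le T$ and points $x_k$. For each $l$, translate $f^k(t_k)$ and $x_k$ by $p_l(0)-p^k_l(t_k)$. By \eqref{e:frozen}, the weights of the translated immersions converge to $\|V_h\|$ in $B_r(p_l(0))$. Along a subsequence, the translated points converge to some $y_l$ or tend to infinity. Let $O_l=B_r(p_l(0))\setminus\cB_{2s}(y_l)$ in the first case and $O_l=B_r(p_l(0))$ in the second. Theorem \ref{t:AH} gives
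\[
\liminf_k\omega_{f^k(t_k)}\big(B_r(p^k_l(t_k))\setminus\cB_s(x_k)\big)\ge\omega_h(O_l)\ge\omega_h(B_r(p_l(0)))-\frac{\gamma}{2L}.
\]
The balls are disjoint, and summing over $l$ gives a contradiction.
\end{proof}

\subsection{The Willmore operator of limit varifolds}

\begin{proposition}\label{p:compact}
Let $h_j$ be admissible immersions into a fixed ball, with $V_{h_j}\to V$. Let $r_j\to0$, and let $P_j=(p_{j,1},\dots,p_{j,L})$ be separated marked points for the radius $r_j$, with $p_{j,l}\to p_l$. Suppose that
\[
d_j:=\|\bW(h_j)\|^2_{2,\R^n\setminus B_{2r_j}(P_j)}
\]
is bounded. Then the following holds.
\begin{enumerate}
\item $V$ is a punctured surface with at most $L+M/\eps_0$ punctures, and $\int|\bW(V)|^2d\|V\|\le\liminf_jd_j$.
\item Let $w_j\colon\Sigma\to\R^n$ be bounded in $L^2(\mu_j)$ and equal to $\bW(h_j)$ outside $h_j^{-1}(B_{4r_j}(P_j))$. Then, for every continuous vector field $X$,
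\[
\int_\Sigma w_j\cdot X\,d\mu_j\to\int\bW(V)\cdot X\,d\|V\|.
\]
If $\Sigma$ is oriented and $(h_j)_\#[\Sigma]\to Z$, then $\int_\Sigma\beta(w_j,e_1,e_2)\,d\mu_j\to Z(\iota_{\bW(V)}\beta)$ for every continuous $3$-form $\beta$, where $e_1,e_2$ is an oriented orthonormal tangent basis.
\item If the vectors $F_{j,l}$ defined by \eqref{e:cut} converge to $F_l$, then for all $X\in C^2_c(\R^n;\R^n)$
\begin{equation}\label{e:force}
\delta\cW(V)(X)=\int\bW(V)\cdot X\,d\|V\|+\sum_{l=1}^LF_l\cdot X(p_l).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The asserted limits depend only on $V$ and $Z$, so we may pass to subsequences. Assume that $\omega_{h_j}\to\omega$, and let
\[
S=\{p_1,\dots,p_L\}\cup\{x:\omega(\{x\})\ge\eps_0\}.
\]
If $x\notin S$, then for some $\rho>0$ and all large $j$ the ball $B_\rho(x)$ misses $B_{4r_j}(P_j)$ and $\omega_{h_j}(B_\rho(x))\le\eps_0$. By Lemma \ref{l:static}, in a smaller ball $A$ is uniformly bounded and $\nabla A$, $\nabla^2A$ are bounded in $L^2$. In a still smaller ball, $V_{h_j}$ is therefore a sum of graphs with small gradient over discs of a fixed radius (see \cite{Langer}). Their number is bounded by \eqref{e:simon}.

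On the graph of $u$ we have $A_{ik}=(0,\partial_{ik}u)^\perp$. Differentiating gives
\[
|D^2u|\le C|A|,\quad |D^3u|\le C(|\nabla A|+|A|^2),\quad|D^4u|\le C(|\nabla^2A|+|A||\nabla A|+|A|^3),
\]
and, with smooth coefficients $c',c''$,
\begin{equation}\label{e:graph}
\bW=(0,g^{ik}g^{lm}\partial_{iklm}u)^\perp+c'(Du)*D^2u*D^3u+c''(Du)*D^2u*D^2u*D^2u.
\end{equation}
Along a subsequence, the graphs thus converge weakly in $W^{4,2}$ and strongly in $C^2$, and $\bW$ converges weakly in $L^2$ on each of them. A partition of unity on $\R^n\setminus S$ gives $\int|A|^2d\|V\|\le M$ and the bound on $\bW(V)$. With Theorem \ref{t:AH}, this proves (1).

The same convergence proves (2) when $X$ and $\beta$ vanish near $S$. For the second assertion, note that $Z$ is locally the sum of the oriented limit sheets, and that $\bW(V)$ is the field $\bW$ of each of them. The general case follows because $\int_{h_j^{-1}(B_\rho(S))}|w_j|\,d\mu_j=O(\rho)$ uniformly in $j$, by \eqref{e:simon}.

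For (3), suppose first that $X$ is constant near each point of $S$. For large $j$,
\[
\delta\cW(V_{h_j})(X)=\int_\Sigma\Big(1-\sum_lb_{j,l}\Big)\bW(h_j)\cdot X\,d\mu_j+\sum_lF_{j,l}\cdot X(p_l).
\]
The integrand in \eqref{e:dW} vanishes near $S$, so the left-hand side tends to $\delta\cW(V)(X)$ by the $C^2$ convergence. The right-hand side converges by (2), and \eqref{e:force} follows.

For general $X$, apply this to $X-Y_\rho$, where
\[
Y_\rho(x)=\sum_{p\in S}\zeta\Big(\frac{x-p}\rho\Big)\big(X(x)-X(p)\big).
\]
The field $Y_\rho$ is supported in $B_{2\rho}(S)$, and $|D^iY_\rho|=O(\rho^{1-i})$ for $i=0,1,2$. The area bound in \eqref{e:simon} passes to $V$. So, by \eqref{e:dWbound},
\[
|\delta\cW(V)(Y_\rho)|\le C(X,S,M)\,(a_\rho^{1/2}+a_\rho),\qquad a_\rho:=\int_{B_{2\rho}(S)}|A|^2\,d\|V\|.
\]
As $\rho\to0$, we have $a_\rho\to0$ and $Y_\rho\to0$ uniformly. This proves \eqref{e:force}.
\end{proof}

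\section{Existence of limit varifolds}\label{sec:exist}

\subsection{The approximate flows}

\begin{proposition}\label{p:approx}
Fix $\kappa\in(0,\infty]$. There are an integer $N\le4M/\eps_0$, times
\[
0=T_0<T_1\le\dots\le T_N<T_{N+1}=\infty\qquad\text{with }T_1=\Tm,
\]
and, for each $j\in\mathbb N$, finite times $0=t_{j,0}\le\dots\le t_{j,N+1}$ with $t_{j,i}\to T_i$ and a continuous family of immersions $f_j(t)$, $0\le t\le t_{j,N+1}$, with $f_j(0)=f_0$, such that for $i=0,\dots,N$:
\begin{enumerate}
\item On $[t_{j,i},t_{j,i+1}]$, $f_j$ is a damped flow with drag $\kappa$, radius $r_{j,i}$, and $L_i\le2M/\eps_0$ separated marked points $P_j(t)$. Moreover $L_0=0$, and $r_{j,i}\to0$ as $j\to\infty$.
\item If $T_i<T<T_{i+1}$, there is $R>0$ such that, for large $j$ and $t\in[t_{j,i},T]$, the marked points have mutual distances at least $R$ and
\[
\omega_{f_j(t)}\big(B_R(x)\setminus B_{r_{j,i}}(P_j(t))\big)\le\eps_0\qquad\text{for all }x\in\R^n.
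\]
\end{enumerate}
If $\Tm=\infty$, then $N=0$.
\end{proposition}

\begin{proof}
Set $\eps=\eps_0/2$. We construct the intervals one after another, for all $j$ at once, and pass to a subsequence at each stage. A stage starts from admissible immersions $h_j$, radii $r_j\to0$, and separated marked points $P_j$ whose number $L$ does not depend on $j$. Its \emph{frozen curvature} is
\[
\beta_j:=\omega_{h_j}(B_{r_j}(P_j))\le M.
\]
The first stage has $h_j=f_0$, $r_j=1/j$ and $L=0$. Within a stage we measure time from its beginning, and we consider only large $j$.

\smallskip
{\bf Step 1: stopping times.} Apply Proposition \ref{p:freeze} to $(h_j,P_j)$ with $r=r_j$, $T=j$ and $\gamma=1/j\le\eps$. Let $\delta_j,s_j$ be the resulting numbers, and let $(f_j(t),P_j(t))$, $t\in[0,T'_j)$, be a damped flow as in Lemma \ref{l:exist}. Write $\omega_{j,t}=\omega_{f_j(t)}$. For $\max\{8r_j,1/j\}\le R\le1$, consider the following conditions on $t\in[0,T'_j)$:
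\begin{itemize}
\item[(i)] $t\ge1/R$;
\item[(ii)] two marked points are at distance at most $R$;
\item[(iii)] $\omega_{j,t}\big(\cB_R(x)\cup\cB_{r_j}(P_j(t))\big)\ge\beta_j+\eps$ for some $x\in\R^n$.
\end{itemize}
In (iii) we can always take $x$ within distance $R$ of the surface. Each condition defines a relatively closed set of times.

Suppose that none of them holds on $[0,t]$. Then $t<j$ and the marked points are separated, so Proposition \ref{p:freeze} applies. Subtracting its conclusion from the negation of (iii), we get
\begin{equation}\label{e:small}
\omega_{j,t}(B_{s_j}(x))\le\eps_0,\qquad\omega_{j,t}\big(B_R(x)\setminus B_{r_j}(P_j(t))\big)\le\eps_0\qquad\text{for all }x.
\end{equation}
If no condition held at any time in $[0,T'_j)$, then $T'_j\le1/R$, and the first inequality together with Proposition \ref{p:cont} would extend the flow. Hence there is a first time $\tau_j(R)<T'_j$ at which one of them holds. The marked points are separated on $[0,\tau_j(R)]$, and $\tau_j(R)$ does not decrease when $R$ decreases.

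\smallskip
{\bf Step 2: the length of the stage.} Along a subsequence, $\tau(1/k):=\lim_j\tau_j(1/k)$ exists for every $k\in\mathbb N$. Put $\tau=\lim_k\tau(1/k)\in[0,\infty]$. Choose $R_j\to0$ so slowly that $R_j\ge\max\{8r_j,1/j\}$ and $\tau_j:=\tau_j(R_j)\to\tau$. The stage ends at time $\tau_j$.

If $T<\tau$, there is a fixed $R$ with $T<\tau_j(R)\le\tau_j$ for large $j$. Together with \eqref{e:small}, this gives (2). In the first stage $f_j$ is the classical flow. Its curvature does not concentrate on compact subintervals of $[0,\Tm)$, so $\tau=\Tm$. If $\tau=\infty$, the construction is finished.

\smallskip
{\bf Step 3: the next stage.} Let $\tau<\infty$. Then (i) fails for $t=\tau_j$, $R=R_j$ and large $j$. Along a subsequence, either (iii) holds for all $j$ at some point $x_j$, or (ii) holds for all $j$. We call the first case a \emph{concentration} and the second a \emph{collision}.

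Consider the points of $P_j(\tau_j)$, together with $x_j$ in case of concentration. We may assume that all their mutual distances converge in $[0,\infty]$. Group together those whose distance tends to zero, and let $P'_j$ contain one point from each group. There are $r'_j\to0$ such that $B_{r'_j}(P'_j)$ contains the closed balls of radius $R_j$ around all the points considered. For large $j$ the points of $P_j'$ are separated for the radius $r'_j$. The next stage starts from $f_j(\tau_j)$, $r'_j$ and $P'_j$.

Let $L'$ and $\beta'_j$ be its number of marked points and its frozen curvature. By (iii) and by Proposition \ref{p:freeze}, respectively,
\[
\begin{aligned}
L'&\le L+1,&\beta'_j&\ge\beta_j+\eps&&\text{after a concentration},\\
L'&\le L-1,&\beta'_j&\ge\beta_j-1/j&&\text{after a collision}.
\end{aligned}
\]

\smallskip
{\bf Conclusion.} The quantity $\liminf_j\beta_j$ lies in $[0,M]$, never decreases from one stage to the next, and increases by at least $\eps$ at each concentration. So there are at most $M/\eps$ concentrations. The number of marked points and the number of collisions are bounded by the number of concentrations. Thus a stage with $\tau=\infty$ is reached after at most $2M/\eps$ steps.
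\end{proof}

\subsection{Convergence in the sense of varifolds}
From now on $\kappa\in[0,\infty]$ is fixed. If $\kappa>0$, we let $f_j$ be given by Proposition \ref{p:approx} and put $\kappa_j=\kappa$.

If $\kappa=0$, we put $\kappa_j=1/j$ and take for $f_j$ one member of the sequence which Proposition \ref{p:approx} provides for the drag $\kappa_j$. We choose it so that it is defined on $[0,j]$, all its radii are at most $1/j$, and its first stage lasts at least until $\min\{\Tm-1/j,j\}$.

In both cases let $r_j$ be the largest radius used by $f_j$. Then $r_j\to0$ and $r_j^2/\kappa_j\to0$. Denote by $v_j$ and $\cD_j$ the velocity and the dissipation, extended by zero after the final time. By \eqref{e:basic},
\begin{equation}\label{e:energy}
\cW(f_j(T))+\int_0^T\cD_j\,dt=\cW(f_0),\qquad\|v_j\|_2\le(1+o(1))\sqrt{\cD_j}.
\end{equation}
By Fatou's lemma,
\begin{equation}\label{e:D}
\cD_\infty(t):=\liminf_j\cD_j(t)\quad\text{belongs to }L^1(0,\infty).
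\end{equation}

\begin{proposition}\label{p:limit}
There are a subsequence, a time $T_*\in[\Tm,\infty]$, and compactly supported integral varifolds $V_t$, $t\ge0$, with mean curvature in $L^2$, such that $V_{f_j(t)}\to V_t$ for every $t<T_*$. Statements (1) and (2) of Theorem \ref{thm:main} hold. For each $T<T_*$, the surfaces $f_j(t)$ and their marked points stay in a fixed ball for $t\le T$ and large $j$.
\end{proposition}

\begin{proof}
By \eqref{e:var}, the area $\cA_j(t)$ of $f_j(t)$ satisfies $|\cA_j'|\le\sqrt M\|v_j\|_2$. By \eqref{e:energy}, a subsequence converges locally uniformly to a function $\cA$ with
\begin{equation}\label{e:area}
|\cA(t)-\cA(s)|\le M|t-s|^{1/2}.
\end{equation}
Let $T_*$ be the first zero of $\cA$, or $\infty$ if there is none. For $t<\Tm$ and large $j$ we have $f_j(t)=f(t)$. Hence $T_*\ge\Tm$.

Let $T<T_*$. On $[0,T]$ the areas $\cA_j$ are bounded above and away from zero, and the diameters are bounded by \eqref{e:simon}. The barycenter $z_j$ satisfies
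\[
\cA_j\dot z_j=\int_\Sigma\big(v_j-(H\cdot v_j)(f_j-z_j)\big)\,d\mu_j,
\]
so it is bounded too. Thus the surfaces stay in a fixed ball. So do the marked points: they are created within distance one of the surface, and they do not move while their distance from it exceeds $4r_j$.

For $\phi\in C^1(\R^n)$, \eqref{e:var} and \eqref{e:energy} show that the functions $t\mapsto\|V_{f_j(t)}\|(\phi)$ are bounded in $W^{1,2}(0,T)$. A diagonal argument gives a subsequence along which the weights converge for every $t<T_*$. Theorem \ref{t:AH} provides $V_t$, and $\|V_t\|(\R^n)=\cA(t)$. For $t\ge T_*$ we set $V_t=0$.
\end{proof}

\section{Velocity of the limit and energy inequality}\label{sec:motion}

Proposition \ref{p:compact} can be used only along subsequences on which $\cD_j(t)$ is bounded, and these depend on $t$. The following lemma turns such information into convergence of time integrals.

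\begin{lemma}\label{l:time}
Let $u_j$ be measurable functions on a bounded interval $I$ with $|u_j|\le C_0\sqrt{\cD_j}$. Suppose that for a.e.\ $t\in I$ there is a number $u(t)$ such that $u_j(t)\to u(t)$ along every subsequence on which $\cD_j(t)$ is bounded. Then $u$ is measurable and $u_j\to u$ in $L^1(I)$.
\end{lemma}

\begin{proof}
On $\{\cD_\infty<\Lambda\}$, $u(t)$ is the limit of $u_j(t)$ over the indices with $\cD_j(t)<\Lambda$. By \eqref{e:D}, $u$ is therefore measurable. For $\theta,\Lambda>0$, the characteristic function of $\{|u_j-u|>\theta,\ \cD_j\le\Lambda\}$ tends to zero a.e., while $\{\cD_j>\Lambda\}$ has measure at most $M/\Lambda$. So $u_j\to u$ in measure. Since $u_j$ is bounded in $L^2(I)$, it converges in $L^1(I)$.
\end{proof}

\begin{proposition}\label{p:motion}
For every $\kappa\in[0,\infty]$, the family $\{V_t\}$ satisfies (a)--(c) of Definition \ref{def:weak} and (1)--(4) of Theorem \ref{thm:main}.
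\end{proposition}

\begin{proof}
It is enough to consider times smaller than $T_*$. Indeed, if $T_*<\infty$, then $\cA(t)\to0$ as $t\uparrow T_*$, and $V_t=0$ afterwards.

Call $t<T_*$ \emph{good} if $\cD_\infty(t)<\infty$ and $t$ is not an endpoint of a stage of any $f_j$. Almost every $t<T_*$ is good. Fix a good $t$ and a subsequence on which $\cD_j(t)$ is bounded. Along a further subsequence the marked points are constant in number and converge. As $\eta=1$ outside the balls of twice the current radius, Proposition \ref{p:compact} applies to $f_j(t)$ with $d_j\le\cD_j(t)$, and we may take $w_j=-v_j(t)$. So $V_t$ is a punctured surface with at most $3M/\eps_0$ punctures. The field $v(\cdot,t)=-\bW(V_t)$ satisfies
\begin{equation}\label{e:vL2}
\int|v|^2\,d\|V_t\|\le\cD_\infty(t).
\end{equation}
By Proposition \ref{p:compact}(2) and Lemma \ref{l:time}, for every continuous field $X(x,t)$ and $T<T_*$,
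\begin{equation}\label{e:vconv}
\int_\Sigma v_j\cdot X\,d\mu_j\to\int v\cdot X\,d\|V_t\|\qquad\text{in }L^1(0,T).
\end{equation}
In particular, the right-hand side is measurable in $t$. By \eqref{e:vL2} and the Riesz theorem, $v$ has a representative in $L^2(d\|V_t\|\,dt)$. This proves (a) and Theorem \ref{thm:main}(3). Condition (b) follows from \eqref{e:energy}, \eqref{e:vL2}, Fatou's lemma and Theorem \ref{t:AH}.

Along a subsequence, $\sqrt M\|v_j\|_2$ converges weakly in $L^2(0,\infty)$ to some $c$. Integrate the second identity of \eqref{e:var} for $f_j$ over $[t_1,t_2]$. The term containing $H$ is at most $\int_{t_1}^{t_2}\sqrt M\|v_j\|_2\sup|\phi(\cdot,t)|\,dt$ in absolute value. The other terms converge by Proposition \ref{p:limit} and \eqref{e:vconv}. This gives (c).

Finally, let $\Sigma$ be oriented and $Z_{j,t}=(f_j(t))_\#[\Sigma]$. By Cartan's formula,
\[
\frac{d}{dt}Z_{j,t}(\alpha)=\int_\Sigma d\alpha(v_j,e_1,e_2)\,d\mu_j.
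\]
So the functions $Z_{j,t}(\alpha)$ are equicontinuous in $t$, and along a subsequence $Z_{j,t}\to Z_t$ for all $t<T_*$. The limit is an integral cycle by the Federer--Fleming closure theorem, and $\|Z_t\|\le\|V_t\|$. Proposition \ref{p:compact}(2) and Lemma \ref{l:time} allow us to pass to the limit in the integrated identity. Setting $Z_t=0$ for $t\ge T_*$, we obtain (4).
\end{proof}

\section{Behavior at the marked points and proof of main results}\label{sec:marked}

\subsection{Vanishing drag}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
Take $\kappa=0$. In view of Proposition \ref{p:motion}, only condition (d) remains. Fix a good time $t$ and a subsequence on which $\cD_j(t)$ is bounded. By the definition of the dissipation,
\begin{equation}\label{e:F}
|F_{j,l}(t)|\le\sqrt{\kappa_j\cD_j(t)}.
\end{equation}
The right-hand side tends to zero. Hence Proposition \ref{p:compact}(3) applies with $F_l=0$ for all $l$, and \eqref{e:force} is condition (d).
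\end{proof}

\subsection{Positive drag}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main2}}]
Take $\kappa\in(0,\infty]$, and let $\mathcal T$ consist of $T_1,\dots,T_N$ and of $T_*$, if it is finite. Since $M\ge16\pi$, this set has at most $CM$ elements. Nothing has to be proved after $T_*$. So let $I$ be a component of $(0,T_*)\setminus\mathcal T$, say $I\subset(T_i,T_{i+1})$.

By Proposition \ref{p:limit}, the marked points $p_{j,l}$ of this stage are locally bounded on $I$. They are constant if $\kappa=\infty$, and satisfy $\kappa\int|\dot p_{j,l}|^2dt\le M$ otherwise. Along a subsequence, they converge locally uniformly and weakly in $W^{1,2}_{loc}(I)$ to curves $p_l$. The graphs of these curves are disjoint by Proposition \ref{p:approx}(2).

\smallskip
{\bf Proof of (1).} Let $t_0\in I$ and $x_0\ne p_l(t_0)$ for all $l$. For small $\rho$ and large $j$, the ball $B_\rho(x_0)$ misses $B_{4r_j}(P_j(t))$ whenever $|t-t_0|\le c_1\rho^4/2$. In this cylinder $f_j$ solves \eqref{e:WF}, and $\omega_{f_j(t)}(B_\rho(x_0))\le\eps_0$ by Proposition \ref{p:approx}(2). Theorem \ref{t:KS} bounds all covariant derivatives of $A$, and hence of $v_j$, in a smaller cylinder around $(x_0,t_0)$.

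Decompose $f_j(t_0)$ near $x_0$ into a bounded number of graphs, as in Proposition \ref{p:compact}. Points and tangent planes move with bounded speed. So, in a still smaller cylinder independent of $j$, these pieces remain graphs and no other part of the surface enters. The graph functions are bounded with all their derivatives in space and time. A subsequence converges smoothly, which proves (1).

\smallskip
{\bf Proof of (2).} Both sides are continuous in $t_1,t_2$ and additive over adjacent intervals. So we may assume $[t_1,t_2]\subset I$. By (1) and \eqref{e:var}, the identity holds for
\[
\phi_\rho(x,t)=\phi(x,t)\prod_l\Big(1-\zeta\Big(\frac{x-p_l(t)}\rho\Big)\Big),
\]
which is $C^1$ in space and absolutely continuous in time. Since $\|V_t\|(B_{2\rho}(p_l))\le CM\rho^2$, the terms in which a derivative falls on the product are bounded by a constant times
\[
\sum_l\int_{t_1}^{t_2}\Big\{\rho\,|\dot p_l|+\Big(\int_{B_{2\rho}(p_l(t))}|v|^2\,d\|V_t\|\Big)^{1/2}\Big\}\,dt.
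\]
By dominated convergence, this tends to zero with $\rho$, and the remaining terms tend to those for $\phi$.

\smallskip
{\bf Proof of (3).} For $\kappa=\infty$ the curves are constant by construction. Let $\kappa<\infty$, let $t\in I$ be good, and take a subsequence on which $\cD_j(t)$ is bounded. The vectors $F_{j,l}(t)$ are bounded by \eqref{e:F}. Any limit point $(F_l(t))_l$ satisfies \eqref{e:force} for $V_t$ and the points $p_l(t)$. These points are distinct, so \eqref{e:force} determines each $F_l(t)$. Lemma \ref{l:time} now gives $F_{j,l}\to F_l$ in $L^1_{loc}(I)$. On the other hand, $F_{j,l}=-\kappa\dot p_{j,l}$ converges weakly to $-\kappa\dot p_l$. Hence $F_l=-\kappa\dot p_l$ a.e., and \eqref{e:force} is the claimed identity.
\end{proof}

\section{Convergence to Willmore surfaces}\label{sec:limit}

\begin{proof}[Proof of Corollary \ref{cor}]
By \eqref{e:area}, $\cA(t)^2$ is at most a constant times $1+t$, and $\cA(t)^2\le M^2(T_*-t)$ if $T_*<\infty$. The function $\cD_\infty$ is integrable, whereas $1/(1+t)$ is not integrable at infinity and $1/(T_*-t)$ is not integrable at $T_*$. In either case there are therefore good times $t_k\uparrow T_*$ with
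\[
\cA(t_k)^2\,\cD_\infty(t_k)\to0.
\]
Choose $x_k\in\operatorname{spt}\|V_{t_k}\|$ and put $\lambda_k=\cA(t_k)^{-1/2}$. Let $\tilde V_k$ be the image of $V_{t_k}$ under $x\mapsto\lambda_k(x-x_k)$. This map preserves $\cW$, multiplies $\int|\bW|^2d\mu$ by $\lambda_k^{-4}=\cA(t_k)^2$, and multiplies the vectors $F_l$ by $\lambda_k^{-1}$.

For each $k$, take $j=j(k)$ large along a subsequence on which $\cD_j(t_k)\to\cD_\infty(t_k)$, and let $h_k=\lambda_k(f_j(t_k)-x_k)$. Using \eqref{e:F}, we can arrange that the following quantities tend to zero as $k\to\infty$:
\[
\lambda_kr_j,\qquad\cA(t_k)^2\cD_j(t_k),\qquad\lambda_k^{-1}\max_l|F_{j,l}(t_k)|.
\]
We can also arrange that $V_{h_k}-\tilde V_k\to0$ weakly, that the area of $h_k$ tends to one, and that its image meets $B_1(0)$. By \eqref{e:simon} these images lie in a fixed ball. By Theorem \ref{t:AH}, along a subsequence $V_{h_k}$ and $\tilde V_k$ converge to an integral varifold $V_\infty$ of area one with $\cW(V_\infty)\le\cW(f_0)$.

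Discard the rescaled marked points at distance more than one from $h_k(\Sigma)$, and pass to a subsequence along which the others converge. Proposition \ref{p:compact} applies with $d_k\to0$ and $F_l=0$. It shows that $V_\infty$ is a punctured surface with $\bW(V_\infty)=0$ and $\delta\cW(V_\infty)=0$.

On each sheet, \eqref{e:graph} is then an elliptic system whose leading coefficients are $C^1$ and whose lower order terms lie in $L^q$ for all $q<\infty$. Hence $u\in W^{4,q}_{loc}$, and Schauder estimates show that $u$ is smooth.
\end{proof}

We close with three questions that our arguments leave open.

\begin{remark}
We do not know whether a single flow can have both the property (d) of Theorem \ref{thm:main} and the space-time regularity of Theorem \ref{thm:main2}. The bound on the speed of the marked points degenerates as $\kappa\to0$, and we lose control of their trajectories. For the same reason, when $\kappa=0$ we obtain the inequality (c) and the exact transport of the cycles $Z_t$, but not the identity in Theorem \ref{thm:main2}(2).
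\end{remark}

\begin{remark}
Condition (d) uses deformations of the ambient space. If several sheets meet at a puncture, it says that the forces on them add up to zero, and it allows the sheets to act on one another. This is what one expects when they are joined by a neck of zero size. It suggests that uniqueness after $\Tm$ would require a rule deciding when such a neck is cut.
\end{remark}

\begin{remark}
Can $T_*$ be finite? By Corollary \ref{cor}, a surface which vanishes in finite time approaches, after rescaling and along a sequence of times, a compact Willmore surface with point singularities. For the classical flow, smooth compact blow-ups are excluded in \cite{CFS} by a \L ojasiewicz--Simon inequality. One may hope that a version of this inequality near punctured surfaces gives $T_*=\infty$.
\end{remark}

\end{document}
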